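\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\ii{\mathrm i}
\newcommand\bC{\mathbb C}
\newcommand\bE{\mathbb E}
\newcommand\bQ{\mathbb Q}
\newcommand\bR{\mathbb R}
\newcommand\bT{\mathbb T}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
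\newcommand\cZ{\mathcal Z}
\newcommand\sT{\mathsf T}
\newcommand\sN{\mathsf N}
\newcommand\sP{\mathsf P}
\newcommand\sQ{\mathsf Q}
\newcommand\sS{\mathsf S}
\newcommand\fm{\mathfrak m}
\newcommand\EE{\mathbf E}
\newcommand\lla{\langle\!\langle}
\newcommand\rra{\rangle\!\rangle}
\newcommand\trn[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{Nonlinear heat equation from a deterministic quantum dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a lattice of interacting quantum spins in a deterministic chaotic magnetic field obeys a nonlinear heat equation in the diffusive limit. There is no noise, and no parameter of the dynamics depends on the size of the system. The convergence is a law of large numbers, uniform in time and valid in every dimension. The diffusivity is given by the Green--Kubo formula, which we show to have a finite, positive limit.
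\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two centuries after Fourier, we are still unable to deduce the law of heat conduction from the motion of the constituents of a solid; see \cite{BLR}. The expected statement is simple. If energy is the only conserved quantity, and space and time are rescaled by $N$ and $N^2$, then the energy density should converge to a solution of
\begin{equation}\label{eq:intro}
\partial_t\rho=\nabla\cdot\big(D(\rho)\nabla\rho\big),
\end{equation}
with $D$ given by the Green--Kubo formula. A convincing derivation should meet three demands. The microscopic dynamics should be deterministic and should not change with $N$. Its components should truly interact, so that $D$ depends on $\rho$. Finally, \eqref{eq:intro} should describe a typical sample, and not only an average over samples.

For stochastic dynamics the last two demands are met by the entropy method of Guo, Papanicolaou and Varadhan \cite{GPV} and by the non-gradient method of Varadhan and Quastel \cite{Va,Qu}; see also \cite{FUY,KL}.

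For deterministic dynamics much less is known. Diffusion is established for independent particles in a periodic Lorentz gas \cite{BS}, and for hard spheres in limits of vanishing density \cite{BGS,DHM}. For finitely many coupled geodesic flows, a mesoscopic equation is obtained in the limit of vanishing coupling \cite{DL}. At fixed coupling, Bricmont and Kupiainen \cite{BK} prove that an initially localized amount of energy spreads diffusively in a lattice of chaotic maps.

The work closest to ours, and our starting point, is that of Canestrari, Liverani and Olla \cite{CLO}. They place each particle of a harmonic chain in a field $\ve^{-1/2}b(\theta_x)$, where $\theta_x$ is updated by an expanding circle map at the times $\ve\mathbb N$. They obtain the linear heat equation for the mean energy, provided that $\ve\le N^{-\alpha}$ with $\alpha>6$. They single out the case of small but fixed $\ve$ as the ultimate goal. They also point out that a law of large numbers is lacking, and that for interacting deterministic models not even the existence of $D(\rho)$ is known.

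Quantum systems are in a similar situation. A single particle in a Markovian random potential is known to diffuse \cite{KS}. With white noise, diffusion is understood when the equations for the correlations close \cite{Zn}, or when the averaged dynamics reduces to a classical exclusion process \cite{BBJ,BHS}. For some interacting chains there are lower bounds on the Green--Kubo integral \cite{Pr,AD}.

In this paper we meet the three demands at once, for a quantum lattice. We keep exactly the field of \cite{CLO}. We replace the oscillators by two-level systems which exchange quanta of energy through a finite range interaction, as in the models of heat conduction of \cite{MMG}. The Heisenberg XXZ magnet is an example. For each small \emph{fixed} $\ve$ we prove that the Green--Kubo formula converges and that the energy profile converges in probability to the solution of \eqref{eq:intro}. We also exhibit an interaction for which $D$ is not constant. We know of no earlier derivation of a nonlinear heat equation from a mechanical dynamics, classical or quantum, without noise and with all parameters fixed. We do not treat classical anharmonic chains; Section \ref{sec:comments} explains the obstacle.

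At fixed $\ve$ there is no limiting stochastic process with which to compare the dynamics, and we use none. The key idea is to measure how much the present state remembers of the past of the field. An expanding map forgets at each step which inverse branch was used, and the entropy production equals the information that the state carried about these branches. This is the mechanism of Ruelle's folding entropy \cite{Ru}. The total production is at most proportional to the volume. We show that it controls, uniformly in the volume, a Dirichlet form of Wigner--Yanase type \cite{WY} which contains all the exchanges of neighboring spins. The proof combines a dimension-free inequality of Lasota--Yorke type \cite{LY} with a comparison of two inverse branches, in the spirit of Dolgopyat's work on compact group extensions \cite{Do}.

With this estimate in hand we can follow the plan of the non-gradient method, with a sector condition as in \cite{Ko}. The Dirichlet form is not that of the dynamics, so the usual coercivity argument is not available. We replace it by the linearization of the same estimate.

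Section \ref{sec:model} contains the model and the results, and Section \ref{sec:basic} some preliminaries. The main estimate is proved in Section \ref{sec:entropy}. Section \ref{sec:FD} treats the Green--Kubo formula, and Sections \ref{sec:hydro} and \ref{sec:final} the hydrodynamic limit. Three appendices contain the remaining proofs.

\section{The deterministic model and the result}\label{sec:model}

Let $d\ge1$, $\bT=\bR/\bZ$ and $\Lambda_N=(\bZ/N\bZ)^d$, with $N$ large. Each site carries a copy of $\bC^2$, with basis $|0\rangle,|1\rangle$ and operators $a=|0\rangle\langle1|$, $n=a^*a$. The product basis is written $|\eta\rangle$, $\eta\in\{0,1\}^{\Lambda_N}$. The level spacing is the unit of energy, so $n_x$ is the energy of site $x$. We set $\cE_N=\sum_xn_x$ and call an operator \emph{neutral} if it commutes with $\cE_N$.

The interaction is $H=\sum_x\tau_xh$. Here $\tau_x$ is the translation by $x$, and $h$ is a fixed self-adjoint neutral operator acting on finitely many sites. Writing $\eta^{xy}$ for $\eta$ with the entries at $x$ and $y$ exchanged, we assume:
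\begin{itemize}
\item[(H1)] $h$ is invariant under permutations and reflections of the coordinates;
\item[(H2)] $\langle\eta^{xy}|H|\eta\rangle\neq0$ whenever $x,y$ are neighbors and $\eta_x\ne\eta_y$.
\end{itemize}
For instance, $H$ can be the sum over bonds of $a_x^*a_y+a_y^*a_x+\Delta n_xn_y$, $\Delta\in\bR$.

Let $f\in\cC^\infty(\bT,\bT)$ satisfy $f'\ge\lambda>1$, and let $p_\star$ be its invariant density, which is smooth and positive. Let $b\in\cC^\infty(\bT,\bR)$. As in \cite{CLO}, we assume:
\begin{itemize}
\item[(H3)] $\int b\,p_\star=0$, and the sum of $b$ over some periodic orbit is not zero.
\end{itemize}
Given $\ve>0$, a coupling constant $s\in(0,1]$ and $\theta\in\bT^{\Lambda_N}$, the spins evolve by the Schr\"odinger equation
\begin{equation}\label{eq:dyn}
\ii\,\partial_tU(t,\theta)=\Big(sH+\ve^{-\frac12}\sum_{x}b\big(f^{\lfloor t/\ve\rfloor}(\theta_x)\big)\,n_x\Big)U(t,\theta),\qquad U(0,\theta)=1.
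\end{equation}
The energy $\cE_N$ is conserved. We have left it out of the Hamiltonian because it has no effect on neutral observables.

\begin{notation}
An \emph{observable} is an operator valued function $g(\theta)$. We denote by $\|g\|$ the supremum of its operator norm, and we set $\partial_x=\partial/\partial\theta_x$ and
\[
g^t(\theta)=U(t,\theta)^*g(\theta)U(t,\theta),\qquad
\fm_N(\vf,g)=\frac1{N^d}\sum_x\vf\Big(\frac xN\Big)\tau_xg .
\]
The empirical energy measure is $\fm_N(\vf)=\fm_N(\vf,n_0)$.
\end{notation}

Chance enters only through the initial conditions.

\begin{definition}\label{def:init}
Let $p_N$ be positive $\cC^1$ probability densities on $\bT^{\Lambda_N}$, and let $R^{\rm in}_N$ be density matrices. They are \emph{admissible with profile} $\rho_0:\bT^d\to[0,1]$ if $\sup_{N,x}\|\partial_x\log p_N\|_\infty<\infty$ and, for all $\vf\in\cC^0(\bT^d)$,
\[
\lim_{N\to\infty}\Tr\Big[R_N^{\rm in}\Big(\fm_N(\vf)-\int\vf\rho_0\Big)^2\Big]=0.
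\]
The expectation of an operator $G$ at the macroscopic time $t$ is
\[
\bE_{N,t}[G]=\int\Tr\big[R_N^{\rm in}G^{N^2t}(\theta)\big]p_N(\theta)\,d\theta .
\]
\end{definition}

No local equilibrium is assumed. The state $R^{\rm in}_N$ may be pure, and it may be entangled.

For $\rho\in[0,1]$ let $\mu_\rho=\prod_x\big(\rho n_x+(1-\rho)(1-n_x)\big)$ be the Gibbs state with energy density $\rho$, and let $\chi=\rho(1-\rho)$. We denote by $\langle\cdot\rangle_\rho$ the expectation in $\mu_\rho$, with the $\theta_x$ independent of density $p_\star$. On the infinite lattice, where $g^t$ is still well defined (see Section \ref{sec:locality}), we set
\[
\lla g,g'\rra=\sum_{x\in\bZ^d}\big(\langle(\tau_xg)g'\rangle_\rho-\langle g\rangle_\rho\langle g'\rangle_\rho\big),\qquad\trn g^2=\lla g,g\rra .
\]
The energy current and the Green--Kubo diffusivity are
\begin{equation}\label{eq:GK}
j_i=\ii s\Big[h,\sum_yy_in_y\Big],\qquad
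D(\rho)=\lim_{t\to\infty}\frac1{2\chi t}\,\trn{\textstyle\int_0^tj_1^{t'}dt'}^2 .
\end{equation}
Let $\Phi(\rho)=\int_0^\rho D$. A solution of the heat equation \eqref{eq:intro} is a weakly continuous family of functions $\rho_t:\bT^d\to[0,1]$ such that, for all smooth $\vf$,
\begin{equation}\label{eq:PDE}
\int\vf\rho_t-\int\vf\rho_0=\int_0^tdt'\int\Phi(\rho_{t'})\,\Delta\vf .
\end{equation}
When $D$ lies between two positive constants, each initial profile gives rise to exactly one solution \cite{Vaz}.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume (H1)--(H3). There is $\ve_0>0$, depending only on $d,h,f,b$, such that the following holds for each fixed $\ve\in(0,\ve_0)$ and $s\in(0,1]$.
\begin{enumerate}
\item[(a)] The limit \eqref{eq:GK} exists and is continuous in $\rho\in(0,1)$. Moreover $C^{-1}s^2\le D(\rho)\le Cs^2$, with $C$ independent of $\rho$ and $s$.
\item[(b)] Take admissible initial conditions with profile $\rho_0$, and let $\rho_t$ solve \eqref{eq:PDE}. Then, for all $\vf\in\cC^0(\bT^d)$,
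\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \bE_{N,t}\Big[\Big(\fm_N(\vf)-\int\vf\rho_t\Big)^2\Big]=0 .
\]
\item[(c)] Local equilibrium and Fourier's law hold. That is, for $t_*>0$, smooth $\vf$ and each neutral operator $g$ acting on finitely many sites,
\begin{align*}
\lim_{N\to\infty}\int_0^{t_*}\bE_{N,t}[\fm_N(\vf,g)]\,dt&=\int_0^{t_*}\!\!\int\vf(u)\langle g\rangle_{\rho_t(u)}\,du\,dt,\\
\lim_{N\to\infty}N\int_0^{t_*}\bE_{N,t}[\fm_N(\vf,j_i)]\,dt&=-\int_0^{t_*}\!\!\int\vf\,D(\rho_t)\,\partial_{u_i}\rho_t\,du\,dt .
\end{align*}
\end{enumerate}
\end{theorem}

The proof ends in Section \ref{sec:final}. We will see there that $\rho_t$ tends weakly to $\bar\rho=\int\rho_0$ as $t\to\infty$. Since (b) is uniform in time, it then covers the other time scales as well.

\begin{corollary}
At microscopic times $t_N$ with $t_N/N^2\to0$ the empirical energy converges in probability to $\rho_0$. If $t_N/N^2\to\infty$, it converges in probability to $\bar\rho$.
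\end{corollary}

The next result, proved in Appendix \ref{app:D}, shows that the limiting equation can indeed be nonlinear.

\begin{proposition}\label{prop:nonlinear}
Let $d=1$, $\ve<\ve_0$ and
\[
H=\sum_x\sqrt{1+n_{x-1}+n_{x+2}}\;(a_x^*a_{x+1}+a_{x+1}^*a_x).
\]
There is $c_\ve>0$ such that $\lim_{s\to0}s^{-2}D(\rho)=c_\ve(1+2\rho)$ for all $\rho\in(0,1)$. Hence $D$ is not constant for each sufficiently small $s$.
\end{proposition}

\subsection{Comments on the results}\label{sec:comments}
The interaction need not be weak: one can take any $h$ and $s=1$. We carry the parameter $s$ only for Proposition \ref{prop:nonlinear}. We do need $\ve$ to be small, and we obtain no rate of convergence.

Statement (b) concerns single realizations. At a given time, for all $\theta$ outside a set of vanishing probability, the unitary evolution \eqref{eq:dyn} produces a state in which $\fm_N(\vf)$ is concentrated near $\int\vf\rho_t$.

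The conserved energy is that of the sites, which in magnetic language is the Zeeman energy. The field commutes with each $n_x$, so all the transport is due to $H$. The expectation of $H$ itself is not conserved. As in \cite{CLO}, the field is external and its dynamics is not invertible.

The finite dimension of the spins is used twice in the main estimate. In Lemma \ref{lem:phase}, near invariance under one rotation controls the generator of rotations. In Lemma \ref{lem:exchange}, products of commutators yield the exchange of two sites. For classical oscillators the first step fails at high frequencies, and the second degenerates where the local energy is small. Thus the classical anharmonic chain at fixed $\ve$ is not covered by our proof.

\section{Dynamics: basic facts}\label{sec:basic}

We set $\sigma=\sqrt\ve\le1$ and $U_k=U(k\ve,\cdot)$. In this section and the next, $C$ denotes constants which depend only on $d,h,f,b$, while $C_k$ may also depend on $k$.

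\subsection{Inverse branches}
After the smooth change of variable $\theta\mapsto\int_0^\theta p_\star$, we may assume that $f$ preserves Lebesgue measure. The inverse branches $\gamma:[0,1)\to\bT$ of $f^k$ then satisfy $\sum_\gamma\gamma'=1$. In particular we still have $f'\ge\lambda>1$, for a new $\lambda$. Admissibility is not affected. Let $S_kb=\sum_{m<k}b\circ f^m$ and
\begin{equation}\label{eq:M}
M=2+\frac{2\|b'\|_\infty}{1-\lambda^{-1}} .
\end{equation}

\begin{lemma}\label{lem:branches}
There are $k$ and two inverse branches $\gamma_1,\gamma_2$ of $f^k$ such that $|S_kb\circ\gamma_1-S_kb\circ\gamma_2|\ge M$ on $[0,1)$.
\end{lemma}
\begin{proof}
For every branch, $|(S_kb\circ\gamma)'|\le\|b'\|_\infty/(\lambda-1)$. By (H3), $S_kb$ vanishes somewhere, while at a suitable periodic point it diverges with $k$. Take $k$ large and the branches through these two points.
\end{proof}

Given $k$ and $\theta\in[0,1)^{\Lambda_N}$, choose independently at each site an inverse branch $\gamma_x$ of $f^k$, with probability $\gamma_x'(\theta_x)$. We write $\EE\,G$ for the expectation of $G((\gamma_x\theta_x)_x)$. This is $\cL_0^kG(\theta)$, where $\cL_0$ is the transfer operator of the product map $\mathbf f$. Observables and states evolve in one step by
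\[
\cK G=(G\circ\mathbf f)^\ve,\qquad\cL R=\cL_0(U_1RU_1^*).
\]
The operator $\cK$ is multiplicative, $\cL\cK=1$, and $\int\Tr(G\,\cL R)=\int\Tr(R\,\cK G)$. Moreover $\cL^kR=\EE(U_kRU_k^*)$. The joint state of field and spins at time $m\ve$ is $\cL^m(p_NR_N^{\rm in})$.

\subsection{Dirichlet forms}
For an operator valued function $\psi(\theta)$ let $\|\psi\|_2^2=\int\Tr\psi^*\psi\,d\theta$. Let $P_{xy}|\eta\rangle=|\eta^{xy}\rangle$, and define
\[
\sT(\psi)^2=\sum_x\|\partial_x\psi\|_2^2,\quad
\sN(\psi)^2=\sum_x\|[n_x,\psi]\|_2^2,\quad
\sP(\psi)^2=\sum_{\{x,y\}}\|[P_{xy},\psi]\|_2^2,
\]
where the last sum is over nearest neighbor bonds. We set
\[
\sQ=\sN+\sP,\qquad\cD=\sT^2+\sN^2+s^2\sP^2 .
\]
For a cube $B$, which may be the whole torus, $\sQ_B$ is defined by restricting the sums to $B$. Let $E_B$ be the average over the conjugations by the phases $\exp(\ii\sum_{x\in B}t_xn_x)$ and by the permutations of $B$.

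\begin{lemma}\label{lem:poincare}
$E_B\psi$ commutes with every neutral operator supported in $B$, and $\|\psi-E_B\psi\|_2\le|B|^2\sQ_B(\psi)$.
\end{lemma}
\begin{proof}
On the sites of $B$, the operator $E_B\psi$ acts only through $\sum_{x\in B}n_x$. This gives the first claim. Averaging over the phase at $x$ is an orthogonal projection which moves $\psi$ by $\|[n_x,\psi]\|_2$. Conjugation by $P_{xy}$ is an isometry which moves $\psi$ by $\|[P_{xy},\psi]\|_2$. Each permutation of $B$ is a product of at most $|B|^2$ transpositions of neighbors. The second claim follows by the triangle inequality.
\end{proof}

\subsection{Short time dynamics}\label{sec:locality}
We use the Lieb--Robinson bound in the following form \cite{LR,NSY}. Let $g$ be supported in $B\subset B'$, and let $g^t_{B'}$ be computed keeping only the terms of the Hamiltonian supported in $B'$. Then
\begin{equation}\label{eq:LR}
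\|g^t-g^t_{B'}\|\le C|B|\,\|g\|\,e^{Ct-\operatorname{dist}(B,(B')^c)} .
\end{equation}
The same holds for the inverse conjugation. The constant does not depend on the on-site terms, hence not on $\ve$ or $\theta$. In particular $g^t$ has an infinite volume limit.

We say that a family of observables $(X_x)_{x\in\Lambda_N}$ is $\cO(\delta)$ if
\[
\Big(\sum_x\|[X_x,\psi]\|_2^2\Big)^{1/2}\le C\delta\,\sQ(\psi)\qquad\text{for all }\psi .
\]
We write $\cO_k(\delta)$ if the constant depends on $k$. Let $\nu_x=\ii[H,n_x]$.

\begin{lemma}\label{lem:short}
Let $t\le1$ and $k\ve\le1$. If the $X_x$ are neutral, have norm at most one, and are supported within distance $C$ of $x$, then $X_x^t=\cO(1)$. Moreover
\begin{gather}
n_x^t=n_x+\cO(st),\qquad(n_x-st\,\nu_x)^t=n_x+\cO(st^2/\sigma),\label{eq:nt}\\
U_k^*\partial_xU_k=-\ii\sigma(S_kb)'(\theta_x)\,n_x+\cO_k(s\sigma^3).\label{eq:dU}
\end{gather}
\end{lemma}
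\begin{proof}
By \eqref{eq:LR}, $X_x^t=\sum_rX_{x,r}$, where $X_{x,r}$ is neutral, is supported in the cube $B(x,r)$, and has norm at most $Ce^{-r}$. Lemma \ref{lem:poincare} gives $\|[X_{x,r},\psi]\|_2\le Ce^{-r}r^{2d}\sQ_{B(x,r)}(\psi)$. Since $\sum_x\sQ_{B(x,r)}^2\le Cr^d\sQ^2$, the first claim follows.

We have $\frac d{dt}n_x^t=s\nu_x^t=\cO(s)$. The commutator of $\nu_x$ with the Hamiltonian in \eqref{eq:dyn} is local and has norm at most $C/\sigma$, so $\frac d{dt}\nu_x^t=\cO(1/\sigma)$. Integrating, we get \eqref{eq:nt}. By Duhamel's formula,
\[
U_k^*\partial_xU_k=-\frac\ii\sigma\int_0^{k\ve}(b\circ f^{\lfloor t/\ve\rfloor})'(\theta_x)\,n_x^t\,dt ,
\]
and \eqref{eq:dU} follows from \eqref{eq:nt}.
\end{proof}

For unitary $V$ we have $\partial_x(V\psi V^*)=V(\partial_x\psi+[V^*\partial_xV,\psi])V^*$. Hence
\begin{equation}\label{eq:TU}
\sT(U_1\psi U_1^*)\le\sT(\psi)+\sigma\|b'\|_\infty\sN(\psi)+C\sigma^3s\,\sQ(\psi).
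\end{equation}

\section{Time evolution of the entropy}\label{sec:entropy}

\subsection{The main estimate}
Let $R$ be a $\cC^1$ function of $\theta$ with values in the positive definite matrices. Throughout this section
\[
R_m=\cL^mR,\qquad\psi_m=\sqrt{R_m},\qquad\Ent(R)=\int\Tr R\log R\,d\theta .
\]

\begin{theorem}\label{thm:key}
There is $\ve_0>0$ such that, for each $\ve<\ve_0$, there is $C_*$, independent of $N$, $s$, $R$ and $T\in\mathbb N$, for which
\[
\sum_{m=0}^T\cD(\psi_m)\le C_*\big(\cD(\psi_0)+\Ent(R_0)-\Ent(R_T)\big).
\]
\end{theorem}

The proof is given in Section \ref{sec:keyproof}. We first show how the theorem will be used. Mixing $R_N^{\rm in}$ with the normalized identity, with weight $e^{-N}$, does not affect Theorem \ref{thm:main}. So we assume from now on that $R_N^{\rm in}>0$.

\begin{corollary}\label{cor:key}
For admissible initial conditions and $R=p_NR_N^{\rm in}$,
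\begin{equation}\label{eq:apriori}
\sup_N\,N^{-d}\sum_{m=0}^\infty\cD(\psi_m)<\infty .
\end{equation}
\end{corollary}
\begin{proof}
Each term of $\cD(\psi_0)$ is bounded uniformly in $N$. We have $\Ent(R_0)\le\sup\log p_N=O(N^d)$, because $p_N$ takes the value $1$ somewhere. Finally $\Ent(R_T)\ge-N^d\log2$ by Jensen's inequality.
\end{proof}

\subsection{On the strategy for the proof of Theorem \ref{thm:key}}
Suppose that no entropy is produced, so that the present state is the same for all pasts of the field. Expansion makes the state regular in $\theta$, and gives $\sT\lesssim\sigma\sN$. Two suitable pasts rotate a spin by angles which differ by at least $M\sigma$. Comparing them gives $M\sigma\sN\lesssim\sT$. Since $M$ is large, $\sT$ and $\sN$ must vanish. The state then commutes with $n_x$ at two different times, hence with $[H,n_x]$, hence with the exchanges.

Each step has an error due to the interaction. An error of fixed size per site would be fatal, because the entropy produced per site and per step is of order $N^{-2}$. The point is that each error is a small multiple of the Dirichlet form itself.

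We will use the following facts, discussed in Appendix \ref{app:sqrt}. For positive definite matrices let $S(A|B)=\Tr(A\log A-A\log B-A+B)$. For self-adjoint $X$ let $|X|_A=\|\frac d{dt}\sqrt{A+tX}|_{t=0}\|_{HS}$, where HS stands for Hilbert--Schmidt. This is a norm in $X$, and $|\ii[X,A]|_A=\|[X,\sqrt A]\|_{HS}$.

\begin{lemma}\label{lem:sqrt}
The functions $S(A|B)$, $\|\sqrt A-\sqrt B\|_{HS}^2$ and $|X|_A^2$ are jointly convex in their two arguments. We have $\|\sqrt A-\sqrt B\|^2_{HS}\le S(A|B)$. If $B\le KA$, then $|B-A|_A\le(1+\sqrt K)\|\sqrt B-\sqrt A\|_{HS}$.
\end{lemma}

In particular, if $X$ is self-adjoint and does not depend on $\theta$, convexity gives
\begin{equation}\label{eq:mono}
\|[X,\psi_m]\|_2\le\|[X^{m\ve},\psi_0]\|_2 .
\end{equation}

\subsection{The entropy produced at a site}
Fix $k$, let $A=U_kRU_k^*$, and set $R^{x,\gamma}=\EE(A\,|\,\gamma_x=\gamma)$. This is the state at step $k$, conditioned on the past of the field at $x$.

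\begin{lemma}\label{lem:site}
The number $\sS_k^2:=\Ent(R_0)-\Ent(R_k)$ is nonnegative, and
\[
\sum_x\sum_\gamma\big\|\sqrt{R^{x,\gamma}}-\psi_k\big\|_2^2\le C_k\sS_k^2 .
\]
\end{lemma}
\begin{proof}
Order the sites. Let $A_{\le x}$ and $A_{<x}$ be the conditional expectations of $A$ given the branches at the sites $y\le x$ and $y<x$. Since $\int\EE\Tr A\log A=\Ent(R_0)$, a telescopic sum gives
\[
\sS_k^2=\sum_x\int\EE\,S(A_{\le x}|A_{<x})\,d\theta .
\]
In the term $x$, average over the branches at $y<x$. By independence and joint convexity, the integrand is at least $\sum_\gamma\gamma'(\theta_x)S(R^{x,\gamma}|R_k)$. We conclude by Lemma \ref{lem:sqrt}, since $\gamma'\ge\|f'\|_\infty^{-k}$.
\end{proof}

\subsection{Three inequalities}

\begin{lemma}[Regularity in the field]\label{lem:field}
\[
\sT(\psi_1)\le\lambda^{-1}\sT(\psi_0)+\sigma\|b'\|_\infty\sN(\psi_0)+C\sigma^3s\,\sQ(\psi_0)+C\sS_1 .
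\]
\end{lemma}
\begin{proof}
Take $k=1$ and differentiate $R_1=\EE A$. Since $\sum_\gamma\gamma''=0$,
\[
\partial_xR_1=\EE\big(\gamma_x'(\theta_x)\,\partial_xA\big)+\sum_\gamma\gamma''(\theta_x)(R^{x,\gamma}-R_1).
\]
We estimate both terms in the norm $|\cdot|_{R_1}$, recalling that $|\partial_xR_1|_{R_1}=\|\partial_x\psi_1\|_{HS}$. By convexity, the squared norm of the first term is at most $\lambda^{-2}\EE\|\partial_x\sqrt A\|^2_{HS}$. So it contributes at most $\lambda^{-1}\sT(U_1\psi_0U_1^*)$ to $\sT(\psi_1)$, and we apply \eqref{eq:TU}. Since $R^{x,\gamma}\le\|f'\|_\infty R_1$, Lemmas \ref{lem:sqrt} and \ref{lem:site} show that the second term contributes at most $C\sS_1$.
\end{proof}

From now on $k,\gamma_1,\gamma_2$ are those of Lemma \ref{lem:branches}. They depend only on $f$ and $b$. We take $\ve$ so small that $k\ve\le1$ and $2k\sigma\|b\|_\infty\le1$.

\begin{lemma}[Rotations]\label{lem:phase}
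\[
\tfrac12M\sigma\,\sN(\psi_k)\le\sT(\psi_0)+C\sigma^3s\,\sQ(\psi_0)+C\sS_k .
\]
\end{lemma}
\begin{proof}
We undo the rotation produced by the field at $x$. Set $V_x=e^{\ii\sigma S_kb(\theta_x)n_x}U_k$ and $\phi_x=V_x\psi_0V_x^*$. By \eqref{eq:nt} and \eqref{eq:dU},
\[
V_x^*\partial_xV_x=\ii\sigma(S_kb)'(\theta_x)\,n_x^{k\ve}+U_k^*\partial_xU_k=\cO(s\sigma^3).
\]
Therefore
\begin{equation}\label{eq:phi}
\Big(\sum_x\|\partial_x\phi_x\|_2^2\Big)^{1/2}\le\sT(\psi_0)+C\sigma^3s\,\sQ(\psi_0).
\end{equation}
For $r=1,2$ let $W_r=e^{\ii\sigma S_kb(\gamma_r\theta_x)n_x}$. Then $\EE(\phi_x^2\,|\,\gamma_x=\gamma_r)=W_rR^{x,\gamma_r}W_r^*$. These two conditional expectations average over the same branches at the other sites. By joint convexity,
\begin{align*}
\big\|W_1\sqrt{R^{x,\gamma_1}}W_1^*-W_2\sqrt{R^{x,\gamma_2}}W_2^*\big\|_{HS}^2
&\le\EE\|\phi_x(\gamma_1\theta_x,\cdot)-\phi_x(\gamma_2\theta_x,\cdot)\|_{HS}^2\\
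&\le\EE\int_\bT\|\partial_x\phi_x(\vartheta,\cdot)\|^2_{HS}\,d\vartheta ,
\end{align*}
where the dot stands for $(\gamma_y\theta_y)_{y\ne x}$. The integral over $\theta$ of the last expression is $\|\partial_x\phi_x\|_2^2$. Hence
\[
\|W_1\psi_kW_1^*-W_2\psi_kW_2^*\|_2\le\|\partial_x\phi_x\|_2+\sum_{r=1,2}\big\|\sqrt{R^{x,\gamma_r}}-\psi_k\big\|_2 .
\]
Now $W_2^*W_1=e^{\ii\beta n_x}$ with $M\sigma\le|\beta|\le1$. The commutator with $n_x$ has eigenvalues $0,\pm1$, so
\[
\|e^{\ii\beta n_x}\psi_ke^{-\ii\beta n_x}-\psi_k\|_{HS}=|e^{\ii\beta}-1|\,\|[n_x,\psi_k]\|_{HS}\ge\tfrac12M\sigma\|[n_x,\psi_k]\|_{HS}.
\]
Take the $\ell^2$ norm in $x$, and use \eqref{eq:phi} and Lemma \ref{lem:site}.
\end{proof}

\begin{lemma}[Exchanges]\label{lem:exchange}
For each integer $1\le l\le1/\ve$, with $C$ independent of $l$,
\[
s\,\sQ(\psi_l)\le\frac C{l\ve}\big(\sN(\psi_l)+\sN(\psi_0)\big)+Cl\sigma\,s\,\sQ(\psi_0).
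\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:mono} to $X=n_x-sl\ve\,\nu_x$. By \eqref{eq:nt},
\[
sl\ve\Big(\sum_x\|[\nu_x,\psi_l]\|_2^2\Big)^{1/2}\le\sN(\psi_l)+\sN(\psi_0)+Csl^2\sigma^3\sQ(\psi_0).
\]
Let $y$ be a neighbor of $x$, and let $B$ be a cube of fixed size containing $x$, $y$ and the support of $\nu_x$. For $\eta\in\{0,1\}^B$ the projection $\Pi_\eta=|\eta\rangle\langle\eta|$ is a polynomial in $(n_z)_{z\in B}$. If $\eta_x\ne\eta_y$, then by (H2) the operator $\Pi_{\eta^{xy}}\nu_x\Pi_\eta$ is a nonzero multiple of $|\eta^{xy}\rangle\langle\eta|$. So $P_{xy}$ is a fixed noncommutative polynomial in $\nu_x$ and $(n_z)_{z\in B}$. By the Leibniz rule,
\[
\|[P_{xy},\psi_l]\|_2\le C\|[\nu_x,\psi_l]\|_2+C\sum_{z\in B}\|[n_z,\psi_l]\|_2 .
\]
The lemma follows, since $s\le1\le1/(l\ve)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}\label{sec:keyproof}
Let $\bar\sT,\bar\sN,\bar\sQ$ be the $\ell^2$ norms over $0\le m\le T$ of $\sT(\psi_m),\sN(\psi_m),\sQ(\psi_m)$. Set $K^2=\cD(\psi_0)+\Ent(R_0)-\Ent(R_T)$. By \eqref{eq:mono} and Lemma \ref{lem:short},
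\[
\sN(\psi_m)+s\,\sQ(\psi_m)\le CK\qquad\text{for }m\ve\le1 .
\]
This bounds the first $k$, or $l$, terms of the sequences. For the other terms we apply the three lemmas, with each $R_m$ in turn as the initial state. Each step of the entropy production is counted at most $k$ times. We obtain
\begin{align*}
(1-\lambda^{-1})\bar\sT&\le\sigma\|b'\|_\infty\bar\sN+C\sigma^3s\bar\sQ+CK,\\
\tfrac12M\sigma\bar\sN&\le\bar\sT+C\sigma^3s\bar\sQ+CK,\\
s\bar\sQ&\le C(l\ve)^{-1}\bar\sN+Cl\sigma s\bar\sQ+C\sqrt l\,K .
\end{align*}
By the choice \eqref{eq:M} of $M$, the first two inequalities give $\bar\sN\le C\ve s\bar\sQ+CK/\sigma$. The third then becomes
\[
s\bar\sQ\le C(l^{-1}+l\sigma)\,s\bar\sQ+C(\sigma^{-3}+\sqrt l)K .
\]
Choose first $l$ large and then $\ve_0$ small, so that $C(l^{-1}+l\sigma)\le\frac12$. This bounds $s\bar\sQ$, then $\bar\sN$, then $\bar\sT$ by a multiple of $K$. \qed

\section{The fluctuation-dissipation relation}\label{sec:FD}

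From now on $\ve<\ve_0$ is fixed. Constants may depend on $\ve$ and, unless we say otherwise, on $s$. In this section we work on $\bZ^d$, with unit vectors $e_i$.

\subsection{Fluxes and the statement}
Let $\cA$ be the real vector space of the self-adjoint neutral observables $g$ with the following property. There are smooth self-adjoint neutral $g_r$, which involve only the spins and the angles in $B(0,r)$, such that $\sup_x\|\partial_x^m(g-g_r)\|=O(r^{-p})$ for all $m,p\ge0$. Let $\cZ\subset\cA$ consist of those $g$ for which the $g_r$ can be chosen with $\langle g_r\rangle_\rho=0$ for all $\rho$.

The space $\cA$ is stable under $g\mapsto g^t$, $\cK$ and $\cL$. Indeed, evolve $g_r$ with the dynamics restricted to $B(0,2r)$. Then \eqref{eq:LR} gives the required approximation for $m=0$. The derivatives $\partial_x^m$ of the approximants are bounded uniformly in $x$ and $r$, so the case $m>0$ follows by interpolation. The restricted dynamics preserves each $\langle\cdot\rangle_\rho$. Hence $\cZ$ contains $\cK v-v$ for all $v\in\cA$, as well as the integrated currents
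\[
J_i=\int_0^\ve j_i^t\,dt,\qquad J_q=\sum_iq_iJ_i\quad(q\in\bR^d).
\]
On $\Lambda_N$ we represent $g$ by $g_{\lfloor N/4\rfloor}$. The resulting errors are smaller than any power of $1/N$, and we omit them.

On neutral operators $\mu_\rho$ is a trace. So $\langle gg'\rangle_\rho$ is a real scalar product on $\cA$ for $\rho\in(0,1)$. Let $L^2_\rho$ be the completion. For both this product and $\lla\cdot,\cdot\rra$, the operator $\cK$ is an isometry and $\cL$ is its adjoint.

Let $\nabla_\alpha$ range over the $d+2$ derivations
\[
\partial_0,\qquad\ii[n_0,\cdot\,],\qquad\ii s[P_{0e_i},\cdot\,],
\]
and let $\nabla_{\alpha,x}$ be their translates. Thus $\cD(\psi)=\sum_{\alpha,x}\|\nabla_{\alpha,x}\psi\|_2^2$. They are antisymmetric and map $\cA$ into $\cZ$.

\begin{definition}
A \emph{flux} of $z\in\cZ$ is a family $G=(G_\alpha)\in\cA^{d+2}$ such that
\begin{equation}\label{eq:flux}
z=\sum_\alpha\nabla_\alpha G_\alpha+\sum_i(\tau_{e_i}-1)z_i\qquad\text{for some }z_i\in\cZ .
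\end{equation}
We set $\|G\|_\rho^2=\sum_\alpha\langle G_\alpha^2\rangle_\rho$. This is a continuous function of $\rho\in[0,1]$.
\end{definition}

The goal of the section is the following result. We put $D(0)=D(1)=s^2$; these two values play no role.

\begin{theorem}\label{thm:FD}
Part (a) of Theorem \ref{thm:main} holds. Moreover, for each $\rho_*\in[0,1]$, $\delta>0$ and $i$, there are $v\in\cA$ and a flux $G$ of
\begin{equation}\label{eq:FD}
J_i+\ve D(\rho_*)(n_{e_i}-n_0)-(\cK v-v)
\end{equation}
such that $\|G\|_\rho\le\delta$ for all $\rho$ near $\rho_*$.
\end{theorem}

\begin{lemma}\label{lem:flux}
Each $z\in\cZ$ has a flux. The observables $J_i$ and $n_{e_i}-n_0$ have fluxes with $\|G\|_\rho\le Cs\sqrt\chi$ and $\|G\|_\rho\le Cs^{-1}\sqrt\chi$ respectively, where $C$ is independent of $s$ and $\rho$.
\end{lemma}
\begin{proof}
Suppose first that $z$ is supported in a cube $B$. Then $\int E_Bz\,d\theta$ is a function of $\sum_{x\in B}n_x$ whose mean vanishes for every $\rho$, so it is zero. Perform this average in elementary steps, as in Lemma \ref{lem:poincare}. The difference $g-\int g\,d\theta_x$ is the derivative of a periodic function of $\theta_x$, and
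\begin{equation}\label{eq:elementary}
g-E_{\{x\}}g=[n_x,[n_x,g]],\qquad g-P_{xy}gP_{xy}=\tfrac12[P_{xy},[P_{xy},g]] .
\end{equation}
We obtain $z=\sum_{x\in B}\sum_\alpha\tau_x\nabla_\alpha g_{\alpha,x}$, with $\sum\|g_{\alpha,x}\|\le Cs^{-1}|B|^2\|z\|$ and similar bounds for the derivatives. Writing $\tau_x-1$ as a telescopic sum, we see that $G_\alpha=\sum_xg_{\alpha,x}$ is a flux. A general $z$ is the sum of the differences of its approximants, and the corresponding series converge.

Let $\Pi$ be the average over all angles and all phases. If $z$ is local and $\Pi z=0$, then no exchange is needed and the factor $s^{-1}$ is absent. By Duhamel's formula, $J_i=sz'+s^2z''$, where $sz'$ is $J_i$ computed with the field alone. Here $z'$ is local, $\Pi z'=0$, and $z''\in\cZ$ satisfies bounds which are uniform in $s$. This accounts for the factor $s$.

The approximants of $z'$ and $z''$ annihilate the two basis vectors which are constant on their supporting cube $B$. Indeed, every commutator of neutral operators does. This property is preserved by the construction above, and it implies $\langle g^2\rangle_\rho\le2|B|\chi\|g\|^2$. This accounts for the factor $\sqrt\chi$. The same remark applies to $n_{e_i}-n_0$.
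\end{proof}

\subsection{First order perturbations of equilibrium}
Fix $\rho\in(0,1)$. Let $\cX$ be the space of the translation invariant linear functionals $\xi$ on $\cZ$ for which there are $\xi_\alpha\in L^2_\rho$ with
\[
\xi(\nabla_\alpha g)=-\langle\xi_\alpha\,g\rangle_\rho\quad\text{for all }g\in\cA .
\]
We set $\|\xi\|^2=\sum_\alpha\langle\xi_\alpha^2\rangle_\rho$. By Lemma \ref{lem:flux}, the map $\xi\mapsto(\xi_\alpha)$ identifies $\cX$ with the orthogonal complement in $(L_\rho^2)^{d+2}$ of the fluxes of $0$. So $\cX$ is a Hilbert space, and $|\xi(z)|\le\|\xi\|\,\|G\|_\rho$ for each flux $G$ of $z$.

The \emph{slope} of $\xi$ is the vector with components $\chi^{-1}\xi(n_{e_i}-n_0)$. We call $\xi$ \emph{stationary} if $\xi(\cK v-v)=0$ for all $v\in\cA$. A pair $Y=(q,g)\in\bR^d\times\cA$ defines an element of $\cX$ of slope $q$, namely
\[
[Y](z)=[q,g](z)=\sum_x\big\langle\big((q\cdot x)n_x+\tau_xg\big)z\big\rangle_\rho .
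\]
The next result is our version of Varadhan's theorem on closed forms. It is proved in Appendix \ref{app:closed}.

\begin{proposition}\label{prop:closed}
Each $\xi\in\cX$ of slope $q$ is a limit in norm of functionals $[q,g]$.
\end{proposition}

The evolution of a pair, and its entropy production, are defined by
\[
\cL(q,g)=(q,\cL(g-J_q)),\qquad\Sigma(q,g)=\trn{g-J_q}^2-\trn{\cL(g-J_q)}^2\ge0 .
\]

\begin{lemma}\label{lem:identities}
Let $Y=(q,g)$ and $w=g-\cL(g-J_q)$. For all $v\in\cA$,
\begin{align}
[Y](v-\cK v)&=\lla w,v\rra,\label{eq:I1}\\
\Sigma(Y)&=-2[Y](J_q)+\trn g^2-\trn{g-w}^2 .\label{eq:I2}
\end{align}
\end{lemma}
\begin{proof}
Let $\ell(v)=\sum_x(q\cdot x)\langle(n_x-\rho)v\rangle_\rho$ and $j_q=\sum_i q_ij_i$. We have $\ell(v\circ\mathbf f)=\ell(v)$, and $\ell(j_q)=0$ because $j_q$ has no diagonal part. For $t\le\ve$ the Hamiltonian does not depend on time, so the maps $v\mapsto v^t$ belong to a group of isometries. The trace property gives $\frac d{dt}\ell(v^t)=-\lla j_q,v^t\rra$. Hence
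\[
\ell(v-\cK v)=\int_0^\ve\lla j_q,(v\circ\mathbf f)^t\rra\,dt=\int_0^\ve\lla j_q^{\ve-t},\cK v\rra\,dt=\lla\cL J_q,v\rra ,
\]
which proves \eqref{eq:I1}. Likewise $\ell(J_q)=-\int_0^\ve\int_0^t\lla j_q,j_q^{t'}\rra\,dt'dt=-\frac12\trn{J_q}^2$. Expanding $\trn{g-J_q}^2$ now gives \eqref{eq:I2}.
\end{proof}

\begin{lemma}\label{lem:linear}
For $Y=(q,g)$ with $q\in\bR e_1$, and all $T$,
\[
\sum_{m=0}^T\|[\cL^mY]\|^2\le2C_*\Big(\|[Y]\|^2+\sum_{m=0}^{T-1}\Sigma(\cL^mY)\Big).
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be a smooth self-adjoint neutral observable on $\Lambda_N$, and let $R=\mu_\rho(1+\delta\Gamma)$. Since $\mu_\rho$ is a function of $\cE_N$, it commutes with $\Gamma$ and $\cL R=\mu_\rho(1+\delta\cL\Gamma)$. As $\delta\to0$,
\begin{align*}
\cD(\sqrt R)&=\tfrac14\delta^2\cD(\mu_\rho^{1/2}\Gamma)+O(\delta^3),\\
\Ent(R)-\Ent(\cL R)&=\tfrac12\delta^2\langle\Gamma^2-(\cL\Gamma)^2\rangle_\rho+O(\delta^3).
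\end{align*}
The operator $\cK\cL$ is an orthogonal projection. So Theorem \ref{thm:key} yields
\begin{equation}\label{eq:lintorus}
\sum_{m=0}^T\cD(\mu_\rho^{1/2}\cL^m\Gamma)\le2C_*\Big(\cD(\mu_\rho^{1/2}\Gamma)+\sum_{m=0}^{T-1}\big\langle((1-\cK\cL)\cL^m\Gamma)^2\big\rangle_\rho\Big).
\end{equation}
We apply this to the tent profile
\[
\Gamma_N(Y)=\sum_x\big(q_1|x_1|\,n_x+\operatorname{sgn}(x_1)\,\tau_xg\big),\qquad-N/2<x_1\le N/2 .
\]
Write $\simeq$ for equality up to a sum $\sum_x\tau_xg_{x,N}$ in which the $g_{x,N}\in\cA$ decay faster than any power of the distance from $x$ to the hyperplanes $x_1=0$ and $x_1=N/2$. The variance and the Dirichlet form of such a sum are $O(N^{d-1})$.

By the definition of the current, $\cK\Gamma_N(q,0)\simeq\Gamma_N(q,J_q)$. Since $\cL\cK=1$, it follows that
\[
\cL\Gamma_N(Y)\simeq\Gamma_N(\cL Y),\qquad(1-\cK\cL)\Gamma_N(Y)\simeq\Gamma_N\big(0,(1-\cK\cL)(g-J_q)\big).
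\]
The last observable has mean zero, and its variance is $N^d\Sigma(Y)+O(N^{d-1})$. Also $\cD(\mu_\rho^{1/2}\Gamma_N(Y))=N^d\|[Y]\|^2+O(N^{d-1})$. Divide \eqref{eq:lintorus} by $N^d$ and let $N\to\infty$.
\end{proof}

\begin{lemma}[Sector condition]\label{lem:sector}
If $\xi\in\cX$ has slope zero and $v\in\cA$, then
\[
|\xi(v-\cK v)|\le C\|\xi\|\,\|[0,v]\|,\qquad\|[0,\cL v]\|\le C\|[0,v]\| .
\]
\end{lemma}
\begin{proof}
We first work on $\Lambda_N$, with the scalar product $(\cdot,\cdot)$ of $\|\cdot\|_2$. Let $\psi(t)=U(t)\psi U(t)^*$ and $h_x=s\tau_xh+\sigma^{-1}b(\theta_x)n_x$. Then
\[
(\psi-\cL\psi,\psi')=\int_0^\ve\sum_x(\ii[h_x,\psi(t)],\psi')\,dt+((1-\cL_0)\psi(\ve),\psi').
\]
Let $B$ be a cube containing the support of $h_x$. By Lemma \ref{lem:poincare}, in the term $x$ we may apply $1-E_B$ to both $\psi(t)$ and $\psi'$. So the sum is at most $C\sQ(\psi(t))\sQ(\psi')$, and $\sQ(\psi(t))\le C\sQ(\psi)$ by Lemma \ref{lem:short}. In the last term we may subtract from $\psi(\ve)$ and $\psi'$ their averages over $\theta$. By the Poincar\'e inequality on $\bT^{\Lambda_N}$, this term is at most $\sT(\psi(\ve))\sT(\psi')$. With \eqref{eq:TU}, we conclude that
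\[
|(\psi-\cL\psi,\psi')|^2\le C\,\cD(\psi)\cD(\psi').
\]
Take $\psi=\mu_\rho^{1/2}\sum_x\tau_xg$ and $\psi'=\mu_\rho^{1/2}\sum_x\tau_xv$, divide by $N^{2d}$, and let $N\to\infty$. This gives the first claim for $\xi=[0,g]$, and Proposition \ref{prop:closed} gives it in general.

In particular $\Sigma(0,v)\le2\lla v-\cL v,v\rra\le C\|[0,v]\|^2$. The second claim follows from Lemma \ref{lem:linear} with $T=1$.
\end{proof}

\subsection{Stationary perturbations}

\begin{lemma}\label{lem:liouville}
If $\xi$ is stationary with slope $q\in\bR e_1$, then $\|\xi\|^2\le-4C_*\,\xi(J_q)$. In particular, a stationary functional of slope zero vanishes.
\end{lemma}
\begin{proof}
Let $Y_r=(q,g_r)$ be any sequence with $[Y_r]\to\xi$, and let $w_r$ be as in Lemma \ref{lem:identities}. By Lemma \ref{lem:sector}, $[\cL Y_r]$ is a Cauchy sequence. For $z\in\cZ$, \eqref{eq:I1} gives
\[
[Y_r](z)-[\cL Y_r](z)=\lla w_r,z\rra=[Y_r](z-\cK z)\longrightarrow0 .
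\]
So $[\cL Y_r]\to\xi$. Moreover, by stationarity and Lemma \ref{lem:sector},
\[
\lla w_r,g_r\rra=([Y_r]-\xi)(g_r-\cK g_r)\longrightarrow0 ,
\]
because $\|[0,g_r]\|$ is bounded. Then \eqref{eq:I2} gives $\limsup_r\Sigma(Y_r)\le-2\xi(J_q)$.

By induction, both conclusions hold for the sequence $\cL^mY_r$, for each $m$. Letting $r\to\infty$ in Lemma \ref{lem:linear}, we find
\[
(T+1)\|\xi\|^2\le2C_*\big(\|\xi\|^2-2T\xi(J_q)\big).
\]
Divide by $T$ and let $T\to\infty$.
\end{proof}

\begin{lemma}\label{lem:existence}
The limit \eqref{eq:GK} exists. For each $q\in\bR^d$ there is exactly one stationary functional $\xi^q$ of slope $q$, and $\xi^q(J_{q'})=-\ve\chi D(\rho)\,q\cdot q'$.
\end{lemma}
\begin{proof}
Uniqueness follows from Lemma \ref{lem:liouville}. Let $Y_m=\cL^m(e_1,0)=(e_1,g_m)$, so that $g_m=-\sum_{r=1}^m\cL^rJ_1$. Summing \eqref{eq:I2} and using Lemma \ref{lem:flux}, we get
\[
\sum_{m<T}\Sigma(Y_m)+\trn{g_T}^2=-2\sum_{m<T}[Y_m](J_1)\le C\sqrt T\Big(\sum_{m<T}\|[Y_m]\|^2\Big)^{1/2}.
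\]
Together with Lemma \ref{lem:linear}, this gives $\sum_{m<T}\|[Y_m]\|^2\le CT$, and then $\trn{g_T}^2\le CT$. So the averages $\xi_T=T^{-1}\sum_{m<T}[Y_m]$ are bounded in $\cX$. They have slope $e_1$, and by \eqref{eq:I1}
\[
\xi_T(\cK v-v)=T^{-1}\lla g_T,v\rra\longrightarrow0 .
\]
Every weak limit point is thus stationary. By uniqueness, $\xi_T$ converges weakly to $\xi^{e_1}$. Finally, since $[e_1,0](J_1)=-\frac12\trn{J_1}^2$ and $\cK$ is an isometry,
\[
-2T\xi_T(J_1)=T\trn{J_1}^2+2\sum_{m<T}\sum_{r=1}^m\lla J_1,\cK^rJ_1\rra=\trn{\textstyle\sum_{m<T}\cK^mJ_1}^2 .
\]
The last sum is $\int_0^{T\ve}j_1^t\,dt$, and an incomplete step adds a term of bounded norm. So the limit \eqref{eq:GK} exists and $\xi^{e_1}(J_1)=-\ve\chi D(\rho)$.

By (H1) and linearity, $\xi^q$ exists for all $q$. By uniqueness, the bilinear form $\xi^q(J_{q'})$ is invariant under permutations and reflections of the coordinates. It is therefore a multiple of $q\cdot q'$.
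\end{proof}

\subsection{Proof of Theorem \ref{thm:FD}}
Let $\xi=\xi^{e_1}$. By Lemmas \ref{lem:flux}, \ref{lem:liouville} and \ref{lem:existence}, with constants independent of $s$ and $\rho$,
\begin{equation}\label{eq:chain}
C^{-1}s^2\chi\le\|\xi\|^2\le4C_*\ve\chi D(\rho)\le Cs\sqrt\chi\,\|\xi\| .
\end{equation}
Hence $\|\xi\|\le Cs\sqrt\chi$ and $C^{-1}s^2\le D\le Cs^2$.

Let $\rho=\rho_*\in(0,1)$. The fluxes of the observables $\cK v-v$, $v\in\cA$, form a linear subspace $\mathcal V$ of $(L^2_\rho)^{d+2}$, which contains the fluxes of $0$. So $\mathcal V^\perp$ is the space of stationary functionals. By Lemma \ref{lem:existence}, these all vanish on $J_i+\ve D(\rho_*)(n_{e_i}-n_0)$. Any flux of this observable therefore lies in the closure of $\mathcal V$. This gives a flux $G$ of \eqref{eq:FD} with $\|G\|_{\rho_*}<\delta$, and the bound persists near $\rho_*$. If $\rho_*\in\{0,1\}$, take $v=0$ and use Lemma \ref{lem:flux}.

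Finally, let $\rho$ be near $\rho_*\in(0,1)$, and apply the functional $\xi^{e_i}$ at density $\rho$ to \eqref{eq:FD}. We get $\ve\chi|D(\rho)-D(\rho_*)|\le C\delta$. So $D$ is continuous. \qed

\section{Hydrodynamic limit}\label{sec:hydro}

In this section $R_m=\cL^mR_0$ is any sequence of normalized states satisfying \eqref{eq:apriori}. We write $\omega_m(G)=\int\Tr R_mG\,d\theta$ and $t_m=m\ve N^{-2}$, and we fix $t_*>0$.

Let $\cM$ be the compact space of the positive measures on $\bT^d$ of mass at most one. The operators $\fm_N(\vf)$ commute, so under $\omega_m$ the empirical measure has a law on $\cM$. We call it $P^N_t$, for $t\in[t_m,t_{m+1})$. A \emph{polynomial} $F$ on $\cM$ is a linear combination of products $\prod_r\fm(\vf_r)$, with smooth $\vf_r$. Its functional derivative is denoted by $F'(u,\fm)$.

\begin{theorem}\label{thm:hydro}
Each subsequence has a further subsequence along which $P_t^N$ converges weakly to some $P_t$, uniformly on $[0,t_*]$. Each $P_t$ is concentrated on the measures $\rho(u)du$ with $0\le\rho\le1$. For every polynomial $F$,
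\begin{equation}\label{eq:liouville}
P_t(F)-P_0(F)=\int_0^tdt'\int P_{t'}(d\rho)\int\Phi(\rho(u))\,\Delta F'(u,\rho)\,du .
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{eq:equi} below, the functions $t\mapsto P^N_t(F)$ are asymptotically equicontinuous. Polynomials are dense in $\cC^0(\cM)$, so a diagonal argument gives the first claim. The second holds because $0\le n_x\le1$. Equation \eqref{eq:liouville} follows from \eqref{eq:evol} and Proposition \ref{prop:fourier}.
\end{proof}

We now prove the facts just used. A \emph{weight} $\Psi(t,u,\fm)$ is a finite sum of functions $1_I(t)\vf(u)F(\fm)$, with $I$ an interval, $\vf$ smooth and $F$ a polynomial. For a family of observables we set
\[
\Av[W_{m,x}]=\ve N^{-d-2}\sum_{m:\,t_m<t_*}\ \sum_x\omega_m(W_{m,x}).
\]
Inside this average, $\Psi$ stands for the operator $\Psi(t_m,x/N,\fm_N)$. If $g\in\cA$, then $g$ is neutral, and so
\[
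[\fm_N(\vf),\tau_yg]=N^{-d}\sum_x\big(\vf(x/N)-\vf(y/N)\big)[n_x,\tau_yg].
\]
Hence, uniformly in $y$,
\begin{equation}\label{eq:commute}
\|[\Psi,\tau_yg]\|+\|\nabla_{\alpha,y}\Psi\|=O(N^{-d-1}).
\end{equation}

\subsection{Observables of mean zero}
Integrating by parts, and using $R_m=\psi_m^2$, we have
\[
|\omega_m(\nabla_{\alpha,x}W)|\le\|\nabla_{\alpha,x}\psi_m\|_2\big(\|W\psi_m\|_2+\|\psi_mW\|_2\big).
\]
By \eqref{eq:apriori} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
N\big|\Av[\nabla_{\alpha,x}W_{m,x}]\big|\le C\Av[W_{m,x}^*W_{m,x}+W_{m,x}W_{m,x}^*]^{1/2}.
\end{equation}
In the next two lemmas the errors are uniform in the intervals $I$.

\begin{lemma}\label{lem:meanzero}
Let $z\in\cZ$ have flux $G$, and let $g\in\cA$. Then
\begin{align}
&N\Av[\Psi\,\tau_xz]=N\sum_\alpha\Av[\nabla_{\alpha,x}(\Psi\,\tau_xG_\alpha)]+O(N^{-1}),\label{eq:mz1}\\
&\Av[\Psi\,\tau_xz]=O(N^{-1}),\qquad\Av[\Psi\,\fm_N(\vf,g)\,\tau_xz]=O(N^{-1}).\label{eq:mz2}
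\end{align}
\end{lemma}
\begin{proof}
Insert \eqref{eq:flux}, use \eqref{eq:commute}, and sum by parts in $x$. We get \eqref{eq:mz1} with the additional term $-\sum_i\Av[\partial_{u_i}\Psi\,\tau_xz_i]$, which is bounded. By \eqref{eq:CS}, this already gives the first bound in \eqref{eq:mz2}. Applied to $z_i$, that bound shows that the additional term is $O(N^{-1})$. The second bound in \eqref{eq:mz2} is obtained like the first, since $\|\nabla_{\alpha,x}\fm_N(\vf,g)\|=O(N^{-d})$.
\end{proof}

\begin{lemma}\label{lem:evolution}
For $t<t'\le t_*$ and $v\in\cA$,
\begin{align}
&P^N_{t'}(F)-P^N_t(F)=\frac N\ve\sum_i\Av[1_{[t,t')}\,\partial_{u_i}F'\,\tau_xJ_i]+O(N^{-1}),\label{eq:evol}\\
&N\Av[\Psi\,\tau_x(\cK v-v)]=O(N^{-1}).\label{eq:cobound}
\end{align}
\end{lemma}
\begin{proof}
In the commutator $[\tau_xh,\fm_N(\vf)]$, expand $\vf$ around $x/N$. Integrating over one step, we get
\[
(\cK-1)\fm_N(\vf)=\frac1N\sum_i\fm_N(\partial_{u_i}\vf,J_i)+\frac1{N^2}\sum_{i,i'}\fm_N(\partial_{u_i}\partial_{u_{i'}}\vf,J_{ii'})+O(N^{-3}).
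\]
Here $J_{ii'}\in\cZ$ is defined like $J_i$, with $y_iy_{i'}/2$ in place of $y_i$. Since $\cK$ is multiplicative, \eqref{eq:commute} gives
\begin{equation}\label{eq:KF}
(\cK-1)F=N^{-d-1}\sum_{x,i}\partial_{u_i}F'(x/N,\fm_N)\,\tau_xJ_i+N^{-2}\mathcal R+O(N^{-3}).
\end{equation}
The term $\mathcal R$ is a finite sum of polynomials, each multiplied by one or two factors $\fm_N(\vf,z)$ with $z\in\cZ$. Its average is $O(N^{-1})$ by \eqref{eq:mz2}. Since $\omega_{m+1}=\omega_m\circ\cK$, summing over $m$ proves \eqref{eq:evol}.

For \eqref{eq:cobound}, let $\Psi=1_I\vf F$ and $W=F\,\fm_N(\vf,v)$. Then
\[
(\cK-1)W=F\,\fm_N(\vf,\cK v-v)+(\cK F-F)\,\fm_N(\vf,\cK v).
\]
The average over $I$ of the left hand side telescopes, and is $O(N^{-2})$. Two spatial averages commute up to $O(N^{-d})$. So by \eqref{eq:KF} and \eqref{eq:mz2}, the average of the last term is $O(N^{-2})$ as well.
\end{proof}

Combining \eqref{eq:evol}, \eqref{eq:mz1} and \eqref{eq:CS}, we obtain
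\begin{equation}\label{eq:equi}
|P^N_{t'}(F)-P^N_t(F)|\le C_F\big(|t'-t|^{1/2}+N^{-1}\big).
\end{equation}
We now fix a subsequence along which $P^N_t\to P_t$. Let $\bQ=dt\,du\,P_t(d\rho)$, a measure on $[0,t_*]\times\bT^d\times\cM$. Weights are dense in $L^2(\bQ)$.

\subsection{Local equilibrium}

\begin{proposition}\label{prop:loceq}
For all $g\in\cA$, $\lim_N\Av[\Psi\,\tau_xg]=\int\Psi\,\langle g\rangle_{\rho(u)}\,d\bQ$.
\end{proposition}
\begin{proof}
By approximation we may assume that $g$ is supported in a cube $B$. Then $g-\int E_Bg\,d\theta\in\cZ$. By \eqref{eq:mz2}, it is enough to treat $g=n_{y_1}\cdots n_{y_r}$ with distinct sites.

Let $g'=n_{y_1'}\cdots n_{y_r'}$, with distinct sites in $B(0,\delta N)$. One passes from $g$ to $g'$ by at most $Cr\delta N$ exchanges of neighbors. By \eqref{eq:elementary}, \eqref{eq:commute} and \eqref{eq:CS}, each exchange alters the average by at most $C/N$. Hence $|\Av[\Psi\,\tau_x(g-g')]|\le C\delta$.

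Average each $y'_l/N$ against an even mollifier $\iota_\delta$ of radius $\delta$. Coinciding sites have vanishing total weight. So, up to an error $C\delta+o(1)$, we may replace $\tau_xg$ by $(\fm_N*\iota_\delta)(x/N)^r$. The resulting average converges to $\int\Psi\,(\rho*\iota_\delta)(u)^r\,d\bQ$. Let $\delta\to0$.
\end{proof}

\subsection{Fourier's law}

\begin{proposition}\label{prop:fourier}
For $dt\,P_t$-almost every $(t,\rho)$ we have $\rho\in H^1(\bT^d)$, and
\[
\lim_N\frac N\ve\Av[\Psi\,\tau_xJ_i]=-\int\Psi\,D(\rho(u))\,\partial_{u_i}\rho(u)\,d\bQ=\int\Phi(\rho(u))\,\partial_{u_i}\Psi\,d\bQ .
\]
\end{proposition}
\begin{proof}
Take finitely many $z^l\in\cZ$, with fluxes $G^l$, and weights $\Psi^l$. Use \eqref{eq:mz1}, and then \eqref{eq:CS} with $W=\sum_l\Psi^l\tau_xG^l_\alpha$. By \eqref{eq:commute} and Proposition \ref{prop:loceq},
\begin{equation}\label{eq:L2}
\limsup_NN\Big|\sum_l\Av[\Psi^l\tau_xz^l]\Big|\le C\Big\|\sum_l|\Psi^l|\,\|G^l\|_{\rho(u)}\Big\|_{L^2(\bQ)} .
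\end{equation}
The constant depends only on the bound \eqref{eq:apriori}, on $d$ and on $\ve$.

For $z=n_{e_i}-n_0$, summation by parts gives $N\Av[\Psi\tau_xz]\to-\int\rho(u)\,\partial_{u_i}\Psi\,d\bQ$. By \eqref{eq:L2}, this functional of $\Psi$ is bounded on $L^2(\bQ)$. So $\rho\in H^1$ almost surely, $\partial_{u_i}\rho\in L^2(\bQ)$, and the limit is $\int\Psi\,\partial_{u_i}\rho\,d\bQ$.

For $z=J_i$, \eqref{eq:L2} and a diagonal argument give a further subsequence along which $\ve^{-1}N\Av[\Psi\tau_xJ_i]\to\int\Psi\mathcal J\,d\bQ$ for all weights, with $\mathcal J\in L^2(\bQ)$. It remains to identify $\mathcal J$.

Fix $\delta>0$. By Theorem \ref{thm:FD} and compactness, $[0,1]$ has a finite Borel partition $(I_l)$ with the following property. For each $l$ there is a point $\rho_l$, within distance $\delta$ of all points of $I_l$, and an observable $z^l$ of the form \eqref{eq:FD} with $\rho_*=\rho_l$, whose flux satisfies $\|G^l\|_\rho\le\delta$ on $I_l$. By \eqref{eq:cobound}, the left hand side of \eqref{eq:L2} is
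\[
\ve\Big|\sum_l\int\Psi^l\big(\mathcal J+D(\rho_l)\partial_{u_i}\rho\big)d\bQ\Big| .
\]
By density, the inequality extends to all $\Psi^l\in L^2(\bQ)$. Choosing $\Psi^l=\Psi\,1_{I_l}(\rho(u))$, we get
\[
\Big\|\mathcal J+\sum_l1_{I_l}(\rho)D(\rho_l)\,\partial_{u_i}\rho\Big\|_{L^2(\bQ)}\le C\delta .
\]
The function $D$ is bounded, and continuous on $(0,1)$. Also $\nabla\rho=0$ almost everywhere on the set where $\rho\in\{0,1\}$. Letting $\delta\to0$, we find $\mathcal J=-D(\rho)\partial_{u_i}\rho=-\partial_{u_i}\Phi(\rho)$. This does not depend on the further subsequence, so the proof is complete.
\end{proof}

\section{Proof of Main Theorem \ref{thm:main}}\label{sec:final}

Part (a) is contained in Theorem \ref{thm:FD}. For the rest we use the classical contraction of the heat equation in $H^{-1}$. Let
\[
\|\phi\|_{-1}^2=\sum_{p\in\bZ^d\setminus\{0\}}\frac{|\hat\phi(p)|^2}{4\pi^2|p|^2}.
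\]
Let $P_t$ be a limit given by Theorem \ref{thm:hydro}, and let $\rho_t$ be a solution of \eqref{eq:PDE}. Suppose that $\int\rho=\int\rho_t$ holds $P_t$-almost surely, and set $y(t)=\int\|\rho-\rho_t\|_{-1}^2P_t(d\rho)$.

Truncated to $|p|\le K$, the function $\|\rho-\rho_t\|^2_{-1}$ is a polynomial in $\rho$ whose coefficients are Lipschitz in $t$. Apply \eqref{eq:liouville} and \eqref{eq:PDE} to it, and let $K\to\infty$ by dominated convergence. For $t<t'$ we get
\[
y(t')-y(t)=-2\int_t^{t'}dr\int P_r(d\rho)\int(\rho-\rho_r)\big(\Phi(\rho)-\Phi(\rho_r)\big)du\le-c\int_t^{t'}y(r)\,dr,
\]
with $c=8\pi^2\inf D>0$. Therefore
\begin{equation}\label{eq:contraction}
y(t)\le e^{-ct}y(0).
\end{equation}
The same computation gives $\|\rho_t-\bar\rho\|_{-1}^2\le e^{-ct}$.

Now take admissible initial conditions. By Corollary \ref{cor:key}, Section \ref{sec:hydro} applies. Each limit has $P_0=\delta_{\rho_0}$, and has total mass $\bar\rho$ at all times because $\cE_N$ is conserved. By \eqref{eq:contraction}, $P_t=\delta_{\rho_t}$. During one step, $\fm_N(\vf)$ changes by $O(N^{-1})$ in norm if $\vf$ is smooth. So (b) holds for smooth $\vf$, uniformly on bounded time intervals.

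Next let $t_N\to\infty$, and fix $t_*$. The states shifted by $\lfloor(t_N-t_*)N^2/\ve\rfloor$ steps still satisfy \eqref{eq:apriori}. Apply \eqref{eq:contraction} to their limits, comparing with the constant solution $\bar\rho$. This gives
\[
\limsup_N\bE_{N,t_N}\Big[\Big(\fm_N(\vf)-\bar\rho\int\vf\Big)^2\Big]\le\|\nabla\vf\|^2_{L^2}\,e^{-ct_*}.
\]
Since $t_*$ is arbitrary and $\rho_{t_N}\to\bar\rho$ weakly, the convergence is uniform on $[0,\infty)$. Continuous $\vf$ are treated by approximation. This proves (b).

In (c) we may assume that $g$ is self-adjoint. The observable $\ve^{-1}\int_0^\ve g^t\,dt$ belongs to $\cA$ and has the same equilibrium means as $g$. So the two statements are Propositions \ref{prop:loceq} and \ref{prop:fourier}, with $\Psi=\vf$ and $P_t=\delta_{\rho_t}$. \qed

\appendix

\section{Square roots and relative entropy}\label{app:sqrt}

\begin{proof}[Proof of Lemma \ref{lem:sqrt}]
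The joint convexity of $S$ is proved in \cite{Lin}, and the joint concavity of $\Tr\sqrt A\sqrt B$ in \cite{WY,Lieb}. The latter gives the convexity of $\|\sqrt A-\sqrt B\|_{HS}^2$. Then $|X|_A^2=\lim_{t\to0}t^{-2}\|\sqrt{A+tX}-\sqrt A\|^2_{HS}$ is convex too.

For positive numbers, $\alpha\log(\alpha/\beta)-\alpha+\beta\ge(\sqrt\alpha-\sqrt\beta)^2$. Sum this over the eigenvalues $\alpha$ of $A$ and $\beta$ of $B$, weighted by the squared overlaps of the eigenvectors. This gives the second claim.

In a basis in which $A$ is diagonal, with eigenvalues $\alpha_r$,
\[
|X|_A^2=\sum_{r,r'}\frac{|X_{rr'}|^2}{(\sqrt{\alpha_r}+\sqrt{\alpha_{r'}})^2}.
\]
With $Z=\sqrt B-\sqrt A$ we have $B-A=\sqrt BZ+Z\sqrt A$. Hence $|B-A|_A\le\|A^{-1/2}\sqrt BZ\|_{HS}+\|Z\|_{HS}$. If $B\le KA$, then $\|A^{-1/2}\sqrt B\|\le\sqrt K$.
\end{proof}

\section{Closed forms}\label{app:closed}

For classical lattice gases the result is in \cite{FUY,KL,BaSa}. Our derivations preserve the degree in a product basis, which allows a direct argument. Such expansions are used for Ginzburg--Landau models in \cite{Sa}.

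\begin{proof}[Proof of Proposition \ref{prop:closed}]
We complexify all spaces; at the end one takes self-adjoint parts. Subtracting $[q,0]$, we may assume that the slope is zero.

An orthonormal basis for the observables of one site is given by the products of $e^{2\pi\ii p\theta}$, $p\in\bZ$, with
\[
1,\qquad\hat n=(n-\rho)/\sqrt\chi,\qquad a/\sqrt\rho,\qquad a^*/\sqrt{1-\rho}.
\]
A \emph{word} $\zeta$ assigns a basis element to each site, equal to $1$ at all but finitely many sites. The number of the other sites is its \emph{degree}. Let $g_\zeta$ be the product of these elements. We keep only the words for which $g_\zeta$ is neutral; they form an orthonormal basis of $L^2_\rho$.

Each $g_\zeta$ is an eigenvector of all the $\partial_x$ and $[n_x,\cdot\,]$. Let $\kappa(\zeta)$ be the sum of the squared moduli of the eigenvalues. We call $\zeta$ \emph{slow} if $\kappa(\zeta)=0$, and \emph{fast} otherwise. A slow word contains only $1$ and $\hat n$, and we identify it with a finite subset of $\bZ^d$. For a fast word, $\kappa(\zeta)\ge1$.

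For fast words $g_\zeta\in\cZ$, and we set $\phi(\zeta)=\xi(g_\zeta)$. For slow words of the same degree $g_\zeta-g_{\zeta'}\in\cZ$, and we define $\phi$, up to a constant, by $\phi(\zeta)-\phi(\zeta')=\xi(g_\zeta-g_{\zeta'})$. The observables $g_\zeta P_{xy}$ form another orthonormal basis, and $[P_{xy},g_\zeta P_{xy}]=g_{\zeta^{xy}}-g_\zeta$. By Parseval's identity and translation invariance,
\begin{equation}\label{eq:parseval}
\|\xi\|^2=\sum_{[\zeta]}\Big(\kappa(\zeta)|\phi(\zeta)|^2+s^2\sum_{\{x,y\}}|\phi(\zeta^{xy})-\phi(\zeta)|^2\Big).
\end{equation}
The first sum runs over the words of positive degree modulo translations.

Each finitely supported function on these classes comes from some $[0,g]$. So we must approximate $\phi$ by such functions in the seminorm \eqref{eq:parseval}. Exchanges preserve the degree and $\kappa$. We may therefore treat separately the fast words and the slow words of a given degree $r$.

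On fast words of degree $r$, at most $2dr$ exchanges act nontrivially. The form \eqref{eq:parseval} is then equivalent to $\sum\kappa|\phi|^2$, and truncation suffices. On slow words of degree one, $\phi$ is constant because the slope is zero.

There remain the slow words of degree $r\ge2$. To each $\mathbf x\in(\bZ^d)^r$ we associate a set $\zeta(\mathbf x)$ of $r$ sites. We place $x_1,\dots,x_r$ in turn, moving each in the direction $e_1$ to the first free site. Let $\tilde\phi(\mathbf x)=\phi(\zeta(\mathbf x))$. If $\mathbf x$ and $\mathbf x'$ are neighbors, then $\zeta(\mathbf x)$ and $\zeta(\mathbf x')$ are joined by a bounded number of exchanges. Each pair $(\zeta,\zeta^{xy})$ is used in this way a bounded number of times. So the discrete gradient of $\tilde\phi$, which is invariant under diagonal translations, is square summable on $(\bZ^d)^r/\bZ^d\cong\bZ^{d(r-1)}$.

Since $\xi$ is translation invariant, the increment of $\tilde\phi$ under the diagonal translation by $e_i$ is a constant. It is also a finite sum of translates of components of the gradient. It is thus square summable on an infinite set, and so it is zero. Hence $\tilde\phi$ is a function on $\bZ^{d(r-1)}$ with square summable gradient.

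Such a gradient is a limit of gradients of finitely supported functions. Indeed, a gradient orthogonal to all of these has harmonic, square summable components, which vanish by Fourier transform. Restrict the approximating functions to distinct points and average them over the permutations of $x_1,\dots,x_r$. This gives the required approximation of $\phi$.
\end{proof}

\section{On the diffusion coefficient $D$}\label{app:D}

\begin{proof}[Proof of Proposition \ref{prop:nonlinear}]
Fix $\rho$, let $\xi=\xi^{e_1}$, and extend it by complex linearity. All constants below are uniform in $s$. By \eqref{eq:chain}, $\|\xi\|\le Cs$. The proof of Lemma \ref{lem:flux} then gives two bounds. First, $\xi(z)=O(1)$ if $z\in\cZ$ satisfies estimates which are uniform in $s$. Second, $\xi(z)=O(s)$ if $z$ is a fixed local observable with $\Pi z=0$.

Let $A=\sqrt{1+n_{-1}+n_2}\;a_0^*a_1$. The squared hopping amplitudes are the rates of a classical gradient lattice gas \cite{FHU}. Precisely,
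\[
[A^*,A]=(1+n_{-1}+n_2)(n_1-n_0)=\tau_1g-g,\qquad g=n_0+n_{-1}n_0+n_0n_1-n_{-1}n_1 .
\]
Every functional $[e_1,g']$ takes on $\tau_1g-g$ the value $\chi\,\partial_\rho\langle g\rangle_\rho$. By Proposition \ref{prop:closed},
\begin{equation}\label{eq:gradient}
\xi([A^*,A])=\chi(1+2\rho).
\end{equation}

For $\phi\in\cC^\infty(\bT^2)$ set $Z_s(\phi)=s^{-1}\xi(\phi(\theta_0,\theta_1)A)$. We have $\phi A=[n_0,\phi A]$ and $(\partial_x\phi)A=\partial_x(\phi A)$. So $|Z_s(\phi)|+|Z_s(\partial_x\phi)|\le C\|\phi\|_{L^2}$ for $x=0,1$. That is, the $Z_s$ are bounded in $H^1(\bT^2)$.

Let $\cW\phi=e^{\ii\sigma(b(\theta_0)-b(\theta_1))}\phi\circ\mathbf f$, an isometry of $L^2(\bT^2)$. By Duhamel's formula,
\[
\cK(\phi A)=(\cW\phi)A+sz'+s^2z'' .
\]
Here $z''\in\cZ$ satisfies uniform estimates. The term $z'$ is local and independent of $s$. It is a sum of commutators of $A$ with the hopping terms of $H$, with coefficients depending on $\theta$. Only the commutator with $A^*$ has a diagonal part. So $\Pi z'=\ell(\phi)[A^*,A]$, for a linear functional $\ell$ independent of $s$ and $\rho$. By stationarity and \eqref{eq:gradient}, each weak limit point $Z$ of $Z_s$, as $s\to0$, solves
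\begin{equation}\label{eq:Z}
Z(\phi-\cW\phi)=\chi(1+2\rho)\,\ell(\phi)\qquad\text{for all }\phi .
\end{equation}

This equation has at most one solution in $H^1$. Indeed, the difference of two solutions is represented by a function $\zeta\in H^1$ with $\cW^*\zeta=\zeta$. Since $\cW$ is an isometry, $\cW\zeta=\zeta$. The map $f\times f$ is ergodic, so $|\zeta|$ is constant. Suppose that $|\zeta|=1$. Differentiating $\cW\zeta=\zeta$ gives
\[
\lambda\|\partial_0\zeta\|_{L^2}\le\|\partial_0\zeta\|_{L^2}+\sigma\|b'\|_\infty ,
\]
so $\|\partial_0\zeta\|_{L^2}<M\sigma/2$ by \eqref{eq:M}. On the other hand, $\cW^k\zeta=\zeta$ and Lemma \ref{lem:branches} give $|\zeta(\gamma_1\theta_0,\theta_1)-\zeta(\gamma_2\theta_0,\theta_1)|\ge M\sigma/2$ almost everywhere. This forces $\|\partial_0\zeta\|_{L^2}\ge M\sigma/2$, a contradiction.

It follows from \eqref{eq:Z} that $Z_s$ converges weakly to $\chi(1+2\rho)Z_*$, with $Z_*$ independent of $\rho$. Modulo translations, $j_1$ equals $\ii s(A-A^*)$. Expanding as before, we find, modulo translations,
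\[
J_1=s(\phi_1A+\bar\phi_1A^*)+s^2z'+s^3z'',\qquad\Pi z'=c'[A^*,A],
\]
where the smooth function $\phi_1$ and the number $c'$ do not depend on $s$ or $\rho$. Therefore
\[
s^{-2}D(\rho)=-\frac{\xi(J_1)}{\ve\chi s^2}\longrightarrow-\frac{2\operatorname{Re}Z_*(\phi_1)+c'}\ve\,(1+2\rho).
\]
The coefficient is positive by the lower bound in Theorem \ref{thm:main}(a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} D. Ampelogiannis, B. Doyon, \emph{Rigorous bound on hydrodynamic diffusion for chaotic open spin chains}, arXiv:2501.07749.

\bibitem{BaSa} K. Bannai, M. Sasada, \emph{Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice}, arXiv:2111.08934.

\bibitem{BBJ} M. Bauer, D. Bernard, T. Jin, \emph{Stochastic dissipative quantum spin chains (I): quantum fluctuating discrete hydrodynamics}, SciPost Phys. \textbf{3} (2017), 033.

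\bibitem{BHS} D. Bernard, F. H\"ubner, S. Scopa, \emph{Interacting quantum symmetric exclusion process}, arXiv:2607.28255.

\bibitem{BGS} T. Bodineau, I. Gallagher, L. Saint-Raymond, \emph{The Brownian motion as the limit of a deterministic system of hard spheres}, Invent. Math. \textbf{203} (2016), 493--553.

\bibitem{BLR} F. Bonetto, J.L. Lebowitz, L. Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, in Mathematical Physics 2000, Imperial College Press, 2000, 128--150.

\bibitem{BK} J. Bricmont, A. Kupiainen, \emph{Diffusion in energy conserving coupled maps}, Comm. Math. Phys. \textbf{321} (2013), 311--369.

\bibitem{BS} L.A. Bunimovich, Ya.G. Sinai, \emph{Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. \textbf{78} (1981), 479--497.

\bibitem{CLO} G. Canestrari, C. Liverani, S. Olla, \emph{Heat equation from a deterministic dynamics}, Invent. Math.; first posted on arXiv in October 2023.

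\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

\bibitem{Do} D. Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. \textbf{130} (2002), 157--205.

\bibitem{DL} D. Dolgopyat, C. Liverani, \emph{Energy transfer in a fast-slow Hamiltonian system}, Comm. Math. Phys. \textbf{308} (2011), 201--225.

\bibitem{FHU} T. Funaki, K. Handa, K. Uchiyama, \emph{Hydrodynamic limit of one-dimensional exclusion processes with speed change}, Ann. Probab. \textbf{19} (1991), 245--265.

\bibitem{FUY} T. Funaki, K. Uchiyama, H.T. Yau, \emph{Hydrodynamic limit for lattice gas reversible under Bernoulli measures}, in Nonlinear Stochastic PDEs, IMA Vol. Math. Appl. 77, Springer, 1996, 1--40.

\bibitem{GPV} M.Z. Guo, G.C. Papanicolaou, S.R.S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. \textbf{118} (1988), 31--59.

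\bibitem{KS} Y. Kang, J. Schenker, \emph{Diffusion of wave packets in a Markov random potential}, J. Stat. Phys. \textbf{134} (2009), 1005--1022.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{Ko} K. Komoriya, \emph{Hydrodynamic limit for asymmetric mean zero exclusion processes with speed change}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{34} (1998), 767--797.

\bibitem{LY} A. Lasota, J.A. Yorke, \emph{On the existence of invariant measures for piecewise monotonic transformations}, Trans. Amer. Math. Soc. \textbf{186} (1973), 481--488.

\bibitem{Lieb} E.H. Lieb, \emph{Convex trace functions and the Wigner--Yanase--Dyson conjecture}, Adv. Math. \textbf{11} (1973), 267--288.

\bibitem{LR} E.H. Lieb, D.W. Robinson, \emph{The finite group velocity of quantum spin systems}, Comm. Math. Phys. \textbf{28} (1972), 251--257.

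\bibitem{Lin} G. Lindblad, \emph{Expectations and entropy inequalities for finite quantum systems}, Comm. Math. Phys. \textbf{39} (1974), 111--119.

\bibitem{MMG} M. Michel, G. Mahler, J. Gemmer, \emph{Fourier's law from Schr\"odinger dynamics}, Phys. Rev. Lett. \textbf{95} (2005), 180602.

\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young, \emph{Quasi-locality bounds for quantum lattice systems I}, J. Math. Phys. \textbf{60} (2019), 061101.

\bibitem{Pr} T. Prosen, \emph{Lower bounds on high-temperature diffusion constants from quadratically extensive almost conserved operators}, Phys. Rev. E \textbf{89} (2014), 012142.

\bibitem{Qu} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. \textbf{45} (1992), 623--679.

\bibitem{Ru} D. Ruelle, \emph{Positivity of entropy production in nonequilibrium statistical mechanics}, J. Stat. Phys. \textbf{85} (1996), 1--23.

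\bibitem{Sa} A. Savu, \emph{Closed and exact functions in the context of Ginzburg--Landau models}, Methods Appl. Anal. \textbf{13} (2006).

\bibitem{Va} S.R.S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in Asymptotic Problems in Probability Theory, Pitman Res. Notes Math. Ser. 283, Longman, 1993, 75--128.

\bibitem{Vaz} J.L. V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford University Press, 2007.

\bibitem{WY} E.P. Wigner, M.M. Yanase, \emph{Information contents of distributions}, Proc. Nat. Acad. Sci. USA \textbf{49} (1963), 910--918.

\bibitem{Zn} M. \v Znidari\v c, \emph{Exact solution for a diffusive nonequilibrium steady state of an open quantum chain}, J. Stat. Mech. (2010), L05002.

\end{thebibliography}
\end{document}
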